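# Irreducible restrictions of representations of simple $p$-adic groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $G$ be a simply connected absolutely simple group over a $p$-adic field, $H$ a proper connected reductive subgroup, and $\pi$ an infinite-dimensional irreducible smooth complex representation of $G$. We determine when $\pi|_H$ has finite length and when it is irreducible. This gives a $p$-adic counterpart of Dynkin's classification of irreducible triples.

## 1. Introduction

Let $F$ be a finite extension of $\mathbb Q_p$. We call $(G,H,\pi)$ an *irreducible triple* if $G$ is a simple group over $F$, $H$ is a proper reductive subgroup, and $\pi$ is an irreducible smooth representation of $G$ which stays irreducible on $H$. Our purpose is to find the triples with $\pi$ infinite-dimensional.

For rational representations the question goes back to Dynkin [Dy], who answered it over $\mathbb C$. Seitz [Se] and Testerman [Te] treated connected subgroups in positive characteristic. Disconnected subgroups were taken up by Ford [Fo] and by Burness, Ghandour, Marion and Testerman [BGMT]. For infinite-dimensional representations of real groups, Kobayashi [Ko, §3] asked when a restriction is irreducible or of finite length, and gave families of examples. Kitagawa [Ki, §4] has related finite length for real groups to open orbits in associated varieties.

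Over $p$-adic fields, the results known to us concern particular representations. Gustafson [Gu] analysed degenerate principal series of $\mathrm{Sp}_{2n}$, which are restrictions from $\mathrm{SL}_{2n}$. Huang, Magaard and Savin [HMS] decomposed minimal representations of $D_4$ under $G_2$. Gan and Gurevich [GG] restricted to $G_2$ the theta lifts from the metaplectic group $\mathrm{Mp}_2$ to $\mathrm{SO}_7$. We know of no earlier classification.

We use one letter for an $F$-group and its group of $F$-points, and work in the following setting.

**Hypothesis 1.** *$G$ is a simply connected absolutely almost simple $F$-group, $H$ is a proper connected reductive $F$-subgroup, and $\pi$ is an infinite-dimensional irreducible smooth complex representation of $G$.*

Let $\mathrm{WF}(\pi)\subseteq\mathfrak g$ be the wave-front set of $\pi$ (see Section 2.3).

**Theorem 1.** *Assume Hypothesis 1. Then $\pi|_H$ has finite length if and only if $(G,H)$ is an $F$-form of a pair in Table 1 and every nonzero $x\in \mathrm{WF}(\pi)$ satisfies the condition in the last column.*

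| Case | $G$ | $H$ | Condition on $x$ |
|---|---|---|---|
| I | $A_{2n-1}$, $n\ge2$ | $C_n$ | minimal nilpotent |
| II | $D_n$, $n\ge4$ | $B_{n-1}$ | $x^2=0$ on the natural module |
| III | $E_6$ | $F_4$ | minimal nilpotent |
| IV | $D_4$ | $G_2$ | minimal nilpotent |
| V | $B_3$ | $G_2$ | rank $2$ on the natural module |

*Table 1.* The embeddings are the standard ones, up to automorphisms of $G$ over $\bar F$.

In cases I–III, $H$ is the fixed group of an $F$-involution $\sigma$, and we put $\pi^\sigma=\pi\circ\sigma$. In case IV, $G$ is the quasi-split group attached to an étale cubic $F$-algebra $E$. In case V, $G$ is split.

**Theorem 2.** *Assume Hypothesis 1. Then $\pi|_H$ is irreducible if and only if the conditions of Theorem 1 are satisfied and one of the following holds:*

1. *we are in case I or II, and $\pi^\sigma\not\cong\pi$;*
2. *we are in case IV, and $E$ is a field which is not Galois over $F$;*
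3. *we are in case V, and $\pi$ is not one of the two constituents of the restriction to $G$ of the minimal representation of split $\mathrm{Spin}_8$.*

**Remark 1.** Let us comment on these statements.

(a) There is no restriction on $p$, on the $F$-form of $G$, or on $\pi$. In particular, $\pi$ may be supercuspidal or non-unitary. We do not treat covering groups.

(b) No irreducible triple has $G$ of type $A_{2n}$, $C_n$, $B_n$ $(n\neq 3)$, $G_2$, $F_4$, $E_6$, $E_7$ or $E_8$.

(c) Examples in Theorem 1 include the Weil representations of unitary groups. They also include the degenerate principal series attached to projective space (case I), the spinor variety (case II) and the quadric (case V).

(d) For the particular representations studied in [Gu], [HMS] and [GG], Theorem 2 overlaps with those papers.

**Corollary 3.** *If $\pi$ is unitary, the same conditions decide whether its Hilbert space completion restricts to a finite sum of irreducible representations of $H$, and whether it restricts irreducibly.*

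We end with a comparison of methods. The central idea of [BGMT], which builds on [Se] and [Fo], is to embed a parabolic subgroup of $H$ in a parabolic subgroup of $G$ defined by levels, stable under the relevant graph automorphism. One then compares the two commutator quotients of the module. The quotient for $G$ is irreducible by Smith's theorem [Sm], and this forces a Clifford-theoretic structure on the quotient for $H$.

For smooth representations, commutator quotients are Jacquet modules, which may be zero or reducible. Our argument for Theorem 2 resembles the one above, but uses Jacquet modules twisted by a character and an analogue of Smith's theorem (Corollary 4.3). Its proof plays two parabolic subgroups against each other, in the spirit of the work of Kazhdan, Gan and Savin on minimal representations [KS, GS]. The list of pairs comes from the theory of shared nilpotent orbits, due to Brylinski and Kostant [BK] and Panyushev [Pa].

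Section 2 collects preliminary results, and Theorem 1 is proved in Section 3. The parabolic embeddings are constructed in Section 4. Cases I–III of Theorem 2 occupy Section 5, and cases IV and V occupy Section 6. Corollary 3 is deduced in Section 7.

## 2. Preliminaries

### 2.1. Notation and terminology

Fix a uniformiser $\varpi$ and a nontrivial character $\psi$ of $F$. The Killing form $\kappa$ of $\mathfrak g$ is nondegenerate on $\mathfrak h$. Write $\mathfrak g=\mathfrak h\oplus\mathfrak m$ with $\mathfrak m=\mathfrak h^\perp$, and let $x\mapsto x_{\mathfrak h}$ be the projection.

An $F$-cocharacter $\nu$ defines *levels* $\mathfrak g_i(\nu)$ and a parabolic subgroup $P(\nu)$ with Lie algebra $\mathfrak g_{\ge0}(\nu)$. If $\exp Y\mapsto\psi(\kappa(x,Y))$ is a character of a given subgroup, we denote that character by $x$.

We recall two standard facts [PR, Pr]. A simply connected semisimple $F$-group has trivial $H^1$ (Kneser's theorem). If it is also almost simple and isotropic, then its group of points is generated by unipotent elements, its proper normal subgroups are central, and its proper open subgroups are compact. The next lemma follows.

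**Lemma 2.1.** *The kernel of $\pi$ is finite, and no nonzero vector is fixed by a nontrivial unipotent $F$-subgroup.*

### 2.2. Commutator quotients

Let $\Pi$ be a smooth representation of a unipotent group $A$, and let $\eta$ be a character of $A$. Put
$$\Pi_{A,\eta}=\Pi/\langle av-\eta(a)v : a\in A,\ v\in\Pi\rangle,$$
and write $v_\eta$ for the image of $v$. This functor is exact. For abelian $A$ we have the following facts [BZ].

- **(Q1)** If $v_\eta=0$ for all $\eta$, then $v=0$. Hence $v$ is fixed by an $F$-subgroup $Z$ if and only if $v_\eta=0$ whenever $\eta|_Z\ne1$.
- **(Q2)** Suppose a character $y$ of an $F$-subgroup $A'$ has only finitely many extensions $\eta$ with $\Pi_{A,\eta}\neq0$. Then $\Pi_{A',y}$ is the direct sum of these spaces.
- **(Q3)** Suppose $\Pi$ is a representation of a group $Q$ in which $A$ is normal, and the orbit $Q\eta$ is open. Then $\Pi$ contains the representation compactly induced from $\Pi_{A,\eta}$, viewed as a module for the stabiliser of $\eta$.

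Call $(\nu,x)$ *nondegenerate* if $x\in\mathfrak g_{-2}(\nu)$ and the form $\kappa(x,[\cdot,\cdot])$ is nondegenerate on $\mathfrak g_1(\nu)$. The Stone–von Neumann theorem then gives
$$\Pi_{\exp\mathfrak g_{\ge2}(\nu),\,x}=\omega\otimes W(\nu,x;\Pi),$$
where $\omega$ is the Heisenberg representation of $\exp\mathfrak g_{\geq1}(\nu)$. The metaplectic cover of the centraliser of $\nu$ and $x$ acts on both factors by genuine representations. Unipotent subgroups lift canonically to this cover. The Schrödinger model gives the following [MVW, Ch. 2].

- **(Q4)** If $I\subseteq \mathfrak g_1(\nu)$ is isotropic, the quotient $\omega_I$ of $\omega$ by $\exp I$ is the Heisenberg representation attached to $I^\perp/I$. An element which stabilises $I$ and is trivial on $I^\perp/I$ acts on $\omega_I$ by a scalar. A unipotent group of such elements acts trivially.

**Lemma 2.2.** *Let $D$ be a unipotent group normalised by a cocharacter $\nu$ whose weights on $\mathrm{Lie}(D)$ are all positive or all negative. Suppose $\nu(F^\times)D$, or a finite central cover of it, acts smoothly on $Y$. If $\nu$ acts by scalars, or if $\dim Y<\infty$, then $D$ acts trivially.*

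*Proof.* In the first case take the stabiliser in $D$ of a vector, and in the second take the kernel of $D$. This subgroup is open and $\nu$-stable, so it equals $D$. ∎

In particular, the metaplectic cover of a simply connected almost simple isotropic group acts by scalars on any finite-dimensional genuine representation.

### 2.3. Wave-front sets

Let $\pi$ have finite length. Near the identity, its character is a combination $\sum c_{\mathcal O}\hat\mu_{\mathcal O}$ of Fourier transforms of nilpotent orbital integrals [HC]. The set $\mathrm{WF}(\pi)$ is the union of the closures of the orbits with $c_{\mathcal O}\neq0$. It is stable under multiplication by squares. We write $\mathcal Z(\pi)$ for its Zariski closure over $\bar F$. This is nonzero if $\dim\pi=\infty$, and $\mathcal Z(\pi^\vee)=\mathcal Z(\pi)$.

**Theorem 2.3** (Mœglin and Waldspurger [MW], Varma [Va]). *Let $(\nu,x)$ be nondegenerate.*

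1. *If $x\notin\mathcal Z(\pi)$, then $W(\nu,x;\pi)=0$.*
2. *If the orbit of $x$ is maximal in $\mathrm{WF}(\pi)$, then $W(\nu,x;\pi)$ has finite nonzero dimension, independent of $\nu$. If the orbit is not in $\mathrm{WF}(\pi)$, this space is zero.*

The metaplectic argument in the next proof is due to Mœglin [Mo].

**Lemma 2.4.** *An orbit of largest dimension in $\mathrm{WF}(\pi)$ is not any of the following: the minimal orbit in type $C_n$ $(n\ge2)$, $F_4$ or $G_2$; the orbit $\tilde A_1$ in type $G_2$; a nonzero orbit with $x^2=0$ in type $B_n$.*

*Proof.* Loke and Savin [LS] proved that $G_2(F)$ has no irreducible representation whose wave-front set is the closure of the minimal orbit.

In the other cases, take $\nu$ from an $\mathfrak{sl}_2$-triple through $x$. The centraliser of the triple contains a copy of $\mathrm{SL}_2(F)$ for which $\mathfrak g_1(\nu)$ is a sum of trivial modules and an odd number of natural modules. This number is $1$ in $C_n$, $5$ in $F_4$, $1$ for $\tilde A_1$, and $2n+1-4k$ for the orbit $(2^{2k},1^{2n+1-4k})$ in $B_n$. So $W(\nu,x;\pi)$ is a nonzero finite-dimensional genuine representation of $\mathrm{Mp}_2(F)$. Since $\mathrm{Mp}_2(F)$ is generated by unipotent elements, this contradicts Lemma 2.2. ∎

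Choose a lattice $\Lambda=\Lambda_{\mathfrak h}\oplus\Lambda_{\mathfrak m}$ with $[\Lambda,\Lambda]\subseteq p^2\Lambda$, so small that the character expansions under consideration hold on it. Put $K_n=\exp\varpi^n\Lambda$. For a subgroup $\mathfrak a\subseteq\mathfrak g$, put $\mathfrak a^*=\{x\in\mathfrak g:\psi(\kappa(x,\mathfrak a))=1\}$.

Let $\mathfrak a\subseteq\Lambda$ be a lattice in $\mathfrak g$ or in $\mathfrak h$ such that $\exp\mathfrak a$ is a group, and let $y$ define a character of it. For large $n$, the multiplicity of $y$ in $\pi^{K_n}$ is
$$\sum c_{\mathcal O}\,\mu_{\mathcal O}\big((y+\mathfrak a^*)\cap(\varpi^n\Lambda)^*\big).\tag{2.1}$$
Indeed, the projector onto this eigenspace is a normalised character of $\exp(\mathfrak a+\varpi^n\Lambda)$, and its Fourier transform is the characteristic function of the displayed set.

**Lemma 2.5.**

1. *If $y$ occurs in $\pi|_{\exp\mathfrak a}$, then $y+\mathfrak a^*$ meets $\mathrm{WF}(\pi)$.*
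2. *If $x\in\Lambda^*$ lies in a maximal orbit of $\mathrm{WF}(\pi)$, then the character $\varpi^{-2n}x$ of $K_n$ occurs in $\pi$ for all large $n$.*

*Proof.* Part (1) is immediate from (2.1). In (2), the set $x+\varpi^n\Lambda^*$ meets only one orbit with $c_{\mathcal O}\neq0$ when $n$ is large. So (2.1) has exactly one nonzero term. ∎

### 2.4. Shared orbits

In this subsection we work over $\bar F$.

**Theorem 2.6** (Panyushev [Pa], completing [BK]). *Let $\mathcal O$ be a nonzero nilpotent orbit. Then $\overline{\mathcal O}\cap\mathfrak m=0$ if and only if $(G,H,\mathcal O)$ is as in Table 1 or one of the following holds:*

- *$(G,H)=(B_n,D_n)$ and $x^2=0$ on $\mathcal O$;*
- *$\mathcal O$ is minimal and $(G,H)$ is $(C_n,C_{n_1}\cdots C_{n_k})$ with $\sum n_i=n$, $(B_4,\mathrm{Spin}_7)$, $(F_4,B_4)$, $(F_4,D_4)$ or $(G_2,A_2)$.*

*In these cases the projection $\overline{\mathcal O}\to\mathfrak h$ is finite, and its image is the closure of a nilpotent orbit.*

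**Lemma 2.7.** *Suppose $\mathfrak h$ has zero centraliser in $\mathfrak g$. Let $\mathcal Z$ be a closed $G$-stable cone on which $q(x)=\kappa(x_{\mathfrak h},x_{\mathfrak h})$ vanishes. Then $\mathcal Z\cap\mathfrak m=0$.*

*Proof.* Otherwise, by Borel's fixed point theorem, $\mathcal Z\cap \mathfrak m$ contains a highest weight vector $x$ for $H$. Its weight $\gamma$ is nonzero because the centraliser is zero. Take $y\in\mathfrak m$ of weight $-\gamma$ with $\kappa(x,y)\ne0$. Then $[y,x]_{\mathfrak h}$ is a nonzero multiple of the toral element dual to $\gamma$, so $q([y,x])\neq0$. But $q([y,x])$ is the coefficient of $t^2$ in $q(e^{t\,\mathrm{ad}\,y}x)$, which vanishes identically. ∎

## 3. Restrictions of finite length

We say that $\pi$ is *small* if $\mathcal Z(\pi)\cap\mathfrak m=0$. By Theorem 2.6 and Lemma 2.4, this is equivalent to the conditions in Theorem 1. So Theorem 1 follows from the next two propositions.

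**Proposition 3.1.** *If $\pi|_H$ has finite length, then $\pi$ is small.*

*Proof.* An open subgroup of $C_G(H)$ fixes a finite generating set of $\pi|_H$, and so acts trivially on $\pi$. By Lemma 2.1, $\mathfrak h$ has zero centraliser.

Let $x\in\Lambda^*$ lie in a maximal orbit of $\mathrm{WF}(\pi)$. By Lemma 2.5(2), the character $\varpi^{-2n}x_{\mathfrak h}$ of $K_n\cap H$ occurs in $\pi|_H$ for all large $n$. Applying Lemma 2.5(1) to $H$, we see that $x_{\mathfrak h}$ is a limit of nilpotent elements of $\mathfrak h$. Hence $q(x)=0$. Thus $q$ vanishes on $\mathcal Z(\pi)$, and Lemma 2.7 applies. ∎

**Proposition 3.2.** *If $\pi$ is small, then $\pi|_H$ has finite length.*

*Proof.* Let $\mathfrak a=\varpi^k\Lambda_{\mathfrak h}$. Since $\mathrm{WF}(\pi)$ is closed, stable under squares, and meets $\mathfrak m$ only in $0$, the set $\mathrm{WF}(\pi)\cap\mathfrak a^*$ is compact. So (2.1), with $y=0$, is eventually constant in $n$. Hence $\pi|_H$ is admissible.

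Let $\rho$ be an irreducible subquotient of $\pi|_H$ of depth $r>0$. By Moy and Prasad [MP], $\rho$ contains a character $y$ of a filtration subgroup $H_{u,r}$, trivial on $H_{u,r+}$, whose dual coset in $\mathfrak h$ contains no nilpotent element. We may take $u$ in a fixed closed alcove.

If $r$ exceeds a constant independent of $\rho$, then $H_{u,r}=\exp\mathfrak h_{u,r}$ with $\mathfrak h_{u,r}\subseteq\Lambda$. Lemma 2.5(1) then shows that the coset contains $x_{\mathfrak h}$ for some $x\in\mathrm{WF}(\pi)$. This element is nilpotent by Theorem 2.6, a contradiction.

So the depths are bounded, and a single compact open subgroup of $H$ has nonzero fixed vectors in every $\rho$. Admissibility now bounds the length. ∎

**Corollary 3.3.** *Let $\pi$ be small.*

1. *The smooth dual of $\pi|_H$ is $\pi^\vee|_H$. In particular, $\pi|_H$ has no trivial submodule or quotient.*
2. *If $\rho$ is a composition factor of $\pi|_H$, then $\mathrm{WF}(\rho)$ lies in the projection of $\mathcal Z(\pi)$.*

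*Proof.* Both $\pi$ and $\pi^\vee$ are $H$-admissible, and their fixed spaces under a compact open subgroup of $H$ are nondegenerately paired. With Lemma 2.1, this gives (1). For (2), apply Lemma 2.5(2) to $\rho$ and Lemma 2.5(1) to $\pi$, and recall that the projection of $\mathcal Z(\pi)$ is closed. ∎

## 4. Parabolic embeddings

From now on $(G,H)$ is in Table 1 and $G$ has a small representation.

### 4.1. The construction

Let $\beta$ be the highest short root of $H$. Then $H$ has an $F$-cocharacter $\lambda$ conjugate to $\beta^\vee$. Indeed, groups of type $G_2$ and $F_4$ split over $F$. Quadratic forms in at least seven variables are isotropic, and so are hermitian forms in at least two variables over the quaternion division algebra.

Write $\mathfrak g_i=\mathfrak g_i(\lambda)$ and $\mathfrak h_i=\mathfrak h\cap\mathfrak g_i$. We have an embedding of parabolic subgroups
$$P_H=L_HU_H\ \le\ P=P(\lambda)=LU.$$
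The levels above $3$ vanish, so $A=\exp\mathfrak g_{\ge2}$ is an abelian normal subgroup of $P$. Put $A_H=A\cap H$, and abbreviate $\Pi_{A,\eta}$ to $\Pi_\eta$.

Below we choose a long root subgroup $Z=\exp(Fz)\le A$ and an opposite root vector $\xi$, with coroot $\mu$. The normaliser of $Z$ is $Q=P(\mu)=MN$. Let $M'$ be the stabiliser of $\xi$ in $M$. For $t\in F^\times$ write
$$\Pi_{Z,t\xi}=\omega_t\otimes\tau_t(\Pi),$$
where $\tau_t(\Pi)=W(\mu,t\xi;\Pi)$ is a representation of the metaplectic cover $\tilde M'$. Let $\Omega$ be the set of characters of $A$ which are nontrivial on $Z$.

**Lemma 4.1.** *We can choose $Z$, $\xi$ and a unipotent subgroup $D\le P$ so that $G=\langle P,Q\rangle$ and the following hold for every small $\pi$.*

1. *Each $\eta\in\Omega$ with $\pi_\eta\ne0$ is $(P\cap Q)$-conjugate to some $t\xi$.*
2. *$D$ fixes $\xi$ and is transitive on the $P$-conjugates of $Z$ on which $\xi$ is nontrivial.*
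3. *$D$ acts trivially on each $\pi_{t\xi}$.*
4. *For every open subgroup $K$ of $P\cap Q$, the set $K\xi$ spans the space of characters of $A$.*

We prove this in the next two subsections. In every case $P$ and $Q$ will contain a common minimal parabolic subgroup and lie in no common proper parabolic subgroup, so they generate $G$.

### 4.2. Cases I–III

Here $\mathfrak g_3=0$. The levels $\mathfrak g_{\pm2}$ are quadratic spaces on which $L$ acts by similitudes, of dimension $4$, $2n-2$ and $8$ in the three cases. In case I they are spaces of $2\times2$ matrices with the determinant. The involution $\sigma$ acts as the reflection fixing $\mathfrak h_{\pm2}$.

Nonzero isotropic vectors are minimal nilpotent. An anisotropic $\eta\in\mathfrak g_{-2}$ is conjugate over $\bar F$ to an element of $\mathfrak m$, and it lies in an $\mathfrak{sl}_2$-triple with cocharacter $\lambda$. So Theorem 2.3 gives
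$$\pi_\eta=0\quad\text{for all anisotropic }\eta.\tag{4.1}$$
Since $A$ acts nontrivially on $\pi$, the space $\mathfrak g_{-2}$ is isotropic over $F$.

Choose any isotropic $\xi\in\mathfrak g_{-2}\setminus\mathfrak h_{-2}$. Then $\xi$ and $\sigma\xi$ span a hyperbolic plane. Let $z,\sigma z$ be the dual isotropic vectors in $\mathfrak g_2$. We obtain two commuting long root subgroups of type $\mathrm{SL}_2$, with coroots $\mu$ and $\mu'=\sigma\mu$, and $\lambda=\mu+\mu'$.

Let $\mathfrak g_{i,j}$ be the levels of $(\mu,\mu')$, so that
$$\mathfrak g_2=Fz\oplus\mathfrak g_{1,1}\oplus F\sigma z,\qquad \mathfrak g_1=\mathfrak g_{1,0}\oplus\mathfrak g_{0,1}.$$
Put $D=\exp\mathfrak g_{-1,1}$ and $D^+=\exp\mathfrak g_{1,-1}\le P\cap Q$. These act on $\mathfrak g_{\pm2}$ as the unipotent radicals of the stabilisers of two opposite isotropic lines. Together with (4.1), this gives parts (1), (2) and (4) of Lemma 4.1.

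The subspace $I=\mathfrak g_{1,1}$ of $\mathfrak g_1(\mu)$ is isotropic, and $I^\perp/I=\mathfrak g_{1,0}$. By (Q4),
$$\pi_{t\xi+c\,\sigma\xi}=(\omega_t)_I\otimes\tau_t(\pi)_{\sigma Z,\,c\,\sigma\xi}.$$
This vanishes for $c\neq0$ by (4.1), so $\sigma Z$ acts trivially on $\tau_t(\pi)$.

Let $M^+$ be the simply connected almost simple normal subgroup of $M'$ containing $\sigma Z$. The normal closure of $\sigma Z$ in $\tilde M'$ maps onto $M^+$. Hence
$$\pi_{t\xi}=(\omega_t)_I\otimes\tau_t(\pi),\quad\text{and the preimage of $M^+$ acts on $\tau_t(\pi)$ by scalars.}\tag{4.2}$$
The image of $\mu'$ lies in $M^+$, so by (Q4) it acts on $\pi_{t\xi}$ by scalars. Lemma 2.2 now shows that
$$D\text{ and }\exp\mathfrak g_{0,1}\text{ act trivially on }\pi_{t\xi}.\tag{4.3}$$
This proves part (3).

### 4.3. Cases IV and V

Let $a$ (short) and $b$ (long) be the simple roots of $H=G_2$, so $\beta=2a+b$. The nonzero weights on $\mathfrak g$ of a split maximal torus of $H$ are the roots of $H$. Let $U_\gamma\le G$ be the corresponding subgroups; for long $\gamma$ they lie in $H$. In case V, the short roots $e_1,e_2,e_3$ of $G$ restrict to $2a+b$, $a+b$, $a$ respectively.

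Take $Z=U_{3a+2b}$ and $D=U_{-b}$. The group $A=U_{2a+b}U_{3a+b}Z$ has Lagrangian image in $N/Z$, so $\pi_{t\xi}=\tau_t(\pi)$. The group $P\cap Q$ is transitive on $\Omega$, and the $P$-conjugates of $Z$ are the lines in the plane $\mathfrak g_3$. This gives parts (1), (2) and (4).

In case IV, $\tau_t(\pi)$ is finite-dimensional by Theorem 2.3, and $a^\vee$ fixes $\xi$ and rescales $D$. So part (3) follows from Lemma 2.2.

In case V we have $M'=\mathrm{SL}_2\times\mathrm{Spin}_3$. The level $\mathfrak g_{-2}$ is spanned by the root spaces of $-e_1$ and $-e_2-e_3$. If $x\in\mathfrak g_{-2}$ has nonzero component in the first of these, then $(\lambda,x)$ is nondegenerate. If both components are nonzero, then $x$ has Jordan type $(3,2,2)$. So
$$\pi_x=0\quad\text{if both components of }x\text{ are nonzero}.\tag{4.4}$$

Let $x=x'+x''$, where $x'$ belongs to the root $-e_1$ and $x''\neq0$ belongs to $-e_2-e_3$. Let $\tau$ be the analogue of $\tau_t(\pi)$ for the long root subgroup $U_{e_2+e_3}$ and the character $x''$. Applying (Q4) with $I=\mathfrak g_3$ gives
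$$\pi_x=\omega_I\otimes\tau_{U_{e_1},\,x'},\tag{4.5}$$
where $\omega_I$ is attached to the span of the root spaces of $e_2$ and $e_3$.

By (4.4), $U_{e_1}$ acts trivially on $\tau$. It is a root subgroup of the factor $\mathrm{Spin}_3$, so that factor acts by scalars. Conjugating back to $Z$, we find that $e_3^\vee$ acts by scalars on $\pi_{t\xi}$. It rescales $D=U_{e_3-e_2}$, so part (3) again follows from Lemma 2.2. This completes the proof of Lemma 4.1.

### 4.4. A substitute for Smith's theorem

**Proposition 4.2.** *Let $\Pi$ be a finite direct sum of small representations, and let $X\subseteq\Pi$ be a $Q$-submodule. Then there is a $G$-submodule $X^*\supseteq X$ such that $X^*_{Z,t\xi}=X_{Z,t\xi}$ for all $t\in F^\times$.*

*Proof.* Put
$$X^*=\{v\in\Pi: v_\eta\in X_\eta\text{ for all }\eta\in\Omega\}.$$
By (Q1), $v\in X^*$ if and only if its image in $\Pi_{Z,t\xi}$ lies in $X_{Z,t\xi}$ for every $t$. So $X^*$ is $Q$-stable and has the required quotients. It remains to show that it is $P$-stable.

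First we claim that
$$gX_\eta=X_{g\eta}\quad\text{whenever } g\in P \text{ and } \eta,\,g\eta\in\Omega.\tag{4.6}$$
By Lemma 4.1(1) we may assume that $\eta=t\xi$. This character is nontrivial on $g^{-1}Zg$. So Lemma 4.1(2) gives $g=ud$ with $u\in P\cap Q$ and $d\in D$. Now $d$ acts trivially on $\Pi_\eta$ and $u$ preserves $X$, which proves (4.6).

Let $v\in X^*$, $g\in P$ and $\eta\in\Omega$ with $\Pi_\eta\ne0$. Choose an open subgroup $K\le P\cap Q$ fixing $gv$. By parts (1) and (4) of Lemma 4.1, there is $k\in K$ with $g^{-1}k\eta\in\Omega$. Then (4.6) gives
$$(gv)_{k\eta}=g\,v_{g^{-1}k\eta}\in X_{k\eta}.$$
Applying $k^{-1}$, we obtain $(gv)_\eta\in X_\eta$. Hence $gv\in X^*$. ∎

**Corollary 4.3.** *Let $\pi$ and $\pi'$ be small.*

1. *The characters $t\xi$ of $Z$ with $\tau_t(\pi)\neq0$ form a single $M$-orbit, and each such $\tau_t(\pi)$ is irreducible.*
2. *If $\tau_t(\pi)\cong\tau_t(\pi')\neq0$, then $\pi\cong\pi'$.*

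*Proof.* Some $\tau_t(\pi)$ is nonzero, by Lemma 2.1. Let $Y$ be a nonzero submodule of it. By (Q3), $\pi$ contains the $Q$-module $X$ compactly induced from $\omega_t\otimes Y$. Since $X^*=\pi$, part (1) follows.

For (2), apply the same construction to the graph of an isomorphism. We obtain a $G$-submodule of $\pi\oplus\pi'$ which is not $0$, $\pi$, $\pi'$ or $\pi\oplus\pi'$. ∎

**Corollary 4.4.** *In cases III and IV there is at most one small representation, and $\dim\tau_t(\pi)=1$ for all $t$.*

*Proof.* In cases III–V the group $M'$ is semisimple and simply connected. So Kneser's theorem shows that $M$ is transitive on the nontrivial characters of $Z$.

In cases III and IV, $\tau_t(\pi)$ is finite-dimensional and $M'$ is generated by unipotent subgroups, which act trivially by Lemma 2.2. So the irreducible genuine representation $\tau_t(\pi)$ is a character which does not depend on $\pi$. Now apply Corollary 4.3(2). ∎

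## 5. The case $H=G^\sigma$

### 5.1. The main result

**Theorem 5.1.** *In cases I–III, a small representation $\pi$ is irreducible on $H$ if and only if $\pi^\sigma\not\cong\pi$.*

The twist $\pi^\sigma$ is again small. So Corollary 4.4 shows that there are no irreducible triples in case III.

### 5.2. Preliminaries

Let $\Sigma$ be the set of $\eta\in\mathfrak g_{-2}\setminus\mathfrak h_{-2}$ with $\pi_\eta\neq0$. It consists of isotropic vectors, and it is nonempty by Lemma 4.1(4). We may therefore choose $\xi\in\Sigma$ in Section 4.2.

Let $C$ be the stabiliser of $\xi$ in $L_H$. It also fixes $\sigma\xi$, so $C\le M'$. Over $\bar F$ these groups are as in Table 2.

| Case | $M'$ | $M^+$ | $C$ |
|---|---|---|---|
| I | $\{(u,g)\in \mathrm{GL}_1\times\mathrm{GL}_{2n-2}:u^2\det g=1\}$ | $\mathrm{SL}_{2n-2}$ | $\mathrm{GL}_1\times\mathrm{Sp}_{2n-4}$ |
| II | $\mathrm{SL}_2\times\mathrm{Spin}_{2n-4}$ | $\mathrm{SL}_2$ | $\mathrm{Spin}_{2n-4}$ |
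| III | $\mathrm{SL}_6$ | $\mathrm{SL}_6$ | $\mathrm{Spin}_6$ |

*Table 2.*

In case I, $u\in\mathrm{GL}_1\le C$ acts as $u$ and $u^{-1}$ on the natural modules of the two commuting copies of $\mathrm{SL}_2$. Thus in every case
$$C\to M'/M^+\text{ is surjective, with simply connected semisimple (or trivial) kernel.}\tag{5.1}$$

**Lemma 5.2.** *The group $CU_H$ acts irreducibly on $\pi_\xi$. If $\pi'$ is small and $\pi'_\xi\cong\pi_\xi$ as $CU_H$-modules, then $\pi'\cong\pi$.*

*Proof.* We have $\mathfrak h_1=\{v+\sigma v:v\in\mathfrak g_{1,0}\}$. By (4.3), $U_H$ acts on $\pi_\xi=(\omega_1)_I\otimes\tau_1(\pi)$ through the irreducible Heisenberg representation on the first factor.

By (5.1) and Kneser's theorem, $M'=CM^+$ on $F$-points. So by (4.2), the modules $\tau_1(\pi)$ and $\tau_1(\pi')$ have the same submodules and homomorphisms for the preimage of $C$ as for $\tilde M'$. Now apply Corollary 4.3. ∎

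**Lemma 5.3.** *The group $L_H$ is transitive on $\Sigma$.*

*Proof.* The group $\langle D,D^+\rangle$ is transitive on isotropic lines, so each $\eta\in\Sigma$ is $L$-conjugate to some $t\xi$. Also $M$ is generated by its Levi subgroup $M\cap L$ together with unipotent elements, and the latter centralise $Z$. So Corollary 4.3(1) shows that $\eta\in L\xi$.

Over $\bar F$, the group $L_H$ is transitive on the isotropic vectors outside $\mathfrak h_{-2}$. Hence $\eta$ defines a class in $H^1(F,C)$, and this class becomes trivial in the cohomology of the stabiliser $(M'\cap L)D$ of $\xi$ in $L$. It is therefore trivial in $H^1(F,M'/M^+)$. By (5.1) and Kneser's theorem, it is trivial. ∎

### 5.3. Proof of Theorem 5.1

If $\pi^\sigma\cong\pi$, an intertwining operator commutes with $H$. It is not scalar, by Lemma 2.1, so $\pi|_H$ is reducible.

Now assume that $\pi^\sigma\not\cong\pi$, and put $y_0=\xi_{\mathfrak h}$. The isotropic extensions of $y_0$ are $\xi$ and $\sigma\xi$. So (4.1) and (Q2) give
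$$\pi_{A_H,y_0}=\pi_\xi\oplus\pi_{\sigma\xi}.$$
As a $CU_H$-module, the second summand is $(\pi^\sigma)_\xi$. By Lemma 5.2, it is either zero, or irreducible and not isomorphic to $\pi_\xi$. If it is nonzero, Lemma 5.3 provides an element of $L_H$ which fixes $y_0$ and interchanges the summands. In both cases,
$$\pi_{A_H,y_0}\text{ is irreducible under the stabiliser of }y_0\text{ in }P_H.\tag{5.2}$$

Let $X$ be a nonzero proper $H$-submodule of $\pi$, and take $0\ne v\in X$. By Lemma 2.1, $v_\eta\neq0$ for some $\eta\in\Omega$. Moving $\eta$ by an open subgroup which fixes $v$, and using Lemma 4.1(4), we may assume that $\eta\in\Sigma$. So $X_{A_H,y}\ne0$ for some anisotropic $y\in\mathfrak h_{-2}$.

The same argument applies to the annihilator $X^\perp\subseteq\pi^\vee$, which is nonzero by Corollary 3.3. Let $y$ be anisotropic with $(X^\perp)_{A_H,y}\neq0$. Take a compact open subgroup $A_0\le A_H$ so large that every character agreeing with $-y$ on $A_0$ is anisotropic. Then $X^\perp$ has an $A_0$-eigenvector with character $y$, so $\pi/X$ has one with character $-y$. By (Q1), $(\pi/X)_{A_H,y'}\neq0$ for some anisotropic $y'$.

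Every anisotropic $y$ with $\pi_{A_H,y}\ne0$ is the restriction of an element of $\Sigma$. By Lemma 5.3, it is $L_H$-conjugate to $y_0$. Hence both $X_{A_H,y_0}$ and $(\pi/X)_{A_H,y_0}$ are nonzero, which contradicts (5.2). ∎

## 6. The case $H=G_2$

### 6.1. The main result

**Theorem 6.1.** *Let $\pi$ be small. In case IV, $\pi|_H$ is irreducible if and only if $\mathrm{Aut}_F(E)=1$. In case V, $\pi|_H$ is reducible if and only if $\pi$ is one of the two constituents of the minimal representation of split $\mathrm{Spin}_8$.*

Note that $\mathrm{Aut}_F(E)=1$ precisely when $E$ is a non-Galois field.

### 6.2. Preliminaries

Put $N_H=N\cap H$. Characters of $N_H$ are binary cubic forms $f$, and $M\cap H\cong\mathrm{GL}_2(F)$ acts on them. The separable forms are the subregular nilpotent elements in $\mathfrak h_{-1}(\mu)$. Their orbits correspond to étale cubic algebras $E_f$.

Over $\bar F$, the characters of $N$ form the space $(\bar F^2)^{\otimes3}$ in case IV and $\bar F^2\otimes S^2\bar F^2$ in case V. Restriction to $N_H$ is multiplication of forms. The characters which satisfy the condition in Table 1 are the pure tensors.

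Let $f$ be separable. Applying Theorem 2.3 with $\nu=2\mu$, and (Q2) to $N/Z$, we get
$$\pi_{N_H,f}=\bigoplus_\eta\pi_{N,\eta},\tag{6.1}$$
where $\eta$ runs over the $F$-rational pure tensors with product $f$. In case IV these correspond to the isomorphisms $E_f\cong E$, as in [HMS]. In case V they correspond to the $F$-rational roots of $f$.

**Lemma 6.2.** *Let $X$ be a submodule or quotient of $\pi|_H$. If $X_{N_H,f}=0$ for all separable $f$, then $X=0$.*

*Proof.* Let $\rho$ be a nontrivial composition factor of $X$. Since $\dim\mathcal Z(\pi)\le10$, Corollary 3.3(2) shows that $\mathrm{WF}(\rho)$ contains no regular element. By Lemma 2.4 it contains a subregular orbit. Then Theorem 2.3 gives $\rho_{N_H,f}\ne0$ for some separable $f$, a contradiction. So all composition factors of $X$ are trivial, and $X=0$ by Corollary 3.3(1). ∎

### 6.3. The case $G=D_4$

The minimal nilpotent elements of $\mathfrak g$ form one $G$-orbit. So by Theorem 2.3(2) and Corollary 4.4, each summand in (6.1) is a line.

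Suppose that $\mathrm{Aut}_F(E)=1$. Then $\pi_{N_H,f}$ is a line if $E_f\cong E$, and is zero for all other separable $f$. If $X$ is an $H$-submodule, it follows that either $X$ or $\pi/X$ satisfies the hypothesis of Lemma 6.2. Hence $\pi|_H$ is irreducible.

Suppose instead that $1\neq s\in\mathrm{Aut}_F(E)$. Then $s$ acts on $G$ and fixes $H$ pointwise. By Corollary 4.4 we have $\pi^s\cong\pi$. The intertwining operator commutes with $H$ and is not scalar, so $\pi|_H$ is reducible.

### 6.4. The case $G=B_3$

Fix $0\neq y\in\mathfrak h_{-2}$. It has a unique extension $x_1$ in the root space of $-e_1$, and a unique extension $x_2$ in that of $-e_2-e_3$. By (4.4) and (Q2),
$$\pi_{A_H,y}=\pi_{x_1}\oplus\pi_{x_2}.$$

For an $H$-submodule $X$, write $X_{A_H,y}=\omega_H\otimes\Phi(X)$, where $\omega_H$ is the Heisenberg representation of $U_H$. Then $\Phi(X)$ is a representation of the cover $\mathrm{Mp}_2(F)$ of $\langle U_{\pm b}\rangle$. The decomposition above gives $\Phi(\pi)=\Phi_1\oplus\Phi_2$.

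**Lemma 6.3.** *The module $\Phi_1$ is a sum of copies of a Weil representation $\omega'=\omega'_+\oplus\omega'_-$ which does not depend on $\pi$. The module $\Phi_2$ is irreducible and determines $\pi$ up to isomorphism.*

*Proof.* The element $x_1$ has Jordan type $(3,1^4)$. So $\pi_{x_1}=\omega\otimes W$, where $W=W(\lambda,x_1;\pi)$ is finite-dimensional, and $\mathrm{Mp}_2(F)$ acts trivially on $W$. The symplectic space $\mathfrak g_1$ is the orthogonal sum of $\mathfrak h_1$ and a plane. So $\omega=\omega_H\otimes\omega'$, and $\Phi_1=\omega'\otimes W$.

By (4.5) and the paragraph following it, $\pi_{x_2}=\omega_I\otimes\tau$, and $e_1^\vee$ acts on this space by scalars. By Lemma 2.2, the root subgroups of $e_1-e_2$ and $e_1-e_3$ act trivially. Now $\mathfrak h_1$ projects isomorphically onto the span of the root spaces of $e_2$ and $e_3$. So $U_H$ acts through $\omega_I$, and $\Phi_2\cong\tau$.

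Finally, $\tau\neq0$ because $M$ is transitive on the nontrivial characters of $Z$. As $\mathrm{Spin}_3$ acts on $\tau$ by scalars, the last assertion follows from Corollary 4.3. ∎

**Lemma 6.4.** *If $\Phi_2\not\cong\omega'_\pm$, then $\pi|_H$ is irreducible.*

*Proof.* For $c\in F^\times$, let $f_c$ be the character of $N_H$ which extends $y$, is trivial on $U_{a+b}\cap H$, and is given by $c$ on $U_b$. With a suitable normalisation, $f_c=u(v^2+cu^2)$. Every separable cubic form with a rational root is conjugate to some $f_c$.

Let $X$ be an $H$-submodule. By (Q4),
$$X_{N_H,f_c}=\Phi(X)_{U_b,c}.$$
The extensions $x_2$ and $x_1$ of $y=uv^2$ are the tensors $u\otimes v^2$ and $v\otimes uv$. So in (6.1), $\Phi_2$ contributes the summand of the root $u=0$, and $\Phi_1$ contributes the remaining summands. Note that the stabiliser of $f_c$ in $\mathrm{GL}_2(F)$ preserves $X_{N_H,f_c}$ and is transitive on the rational roots of $f_c$.

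By Lemma 6.3 and our assumption, either $\Phi_2\subseteq\Phi(X)$ or $\Phi(X)\subseteq\Phi_1$.

In the first case, $X_{N_H,f_c}$ contains one of the summands in (6.1). By transitivity it contains all of them. So $\pi/X=0$ by Lemma 6.2.

In the second case, $X_{N_H,f_c}$ has zero projection to one of the summands, and hence to all of them. So $X=0$ by Lemma 6.2. ∎

By Lemmas 6.3 and 6.4, at most two small representations are reducible on $H$. It remains to exhibit two.

Let $\Pi$ be the minimal representation of split $\mathrm{Spin}_8$ [KS]. It is the small representation in case IV with $E=F^3$. By Corollary 4.4, the group $S_3=\mathrm{Aut}_F(E)$ acts projectively on $\Pi$, commuting with $H$. Since $S_3$ has trivial Schur multiplier, we may take this action to be linear. A transposition has fixed group $G=\mathrm{Spin}_7$. Let $\Pi^\pm$ be its eigenspaces, both of which are nonzero.

By Theorem 1 (case II) and Corollary 3.3, $\Pi|_G$ has finite length and no trivial submodule or quotient. Its nontrivial composition factors are small for $(B_3,G_2)$, because the projection of a minimal nilpotent element of $\mathfrak{so}_8$ has rank at most $2$.

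The Heisenberg radical of $\mathrm{Spin}_8$ is a central product of $N$ and a three-dimensional Heisenberg group. So Corollary 4.4 shows that $\tau_t(\Pi|_G)$ is a Weil representation of $\mathrm{Mp}_2(F)$, which has two inequivalent composition factors. Each nontrivial composition factor of $\Pi|_G$ contributes to it. Therefore $\Pi^+$ and $\Pi^-$ are irreducible and inequivalent.

For a split form $f$, the group $S_3$ permutes simply transitively the six lines in the decomposition (6.1) of $\Pi_{N_H,f}$. So all three irreducible representations of $S_3$ occur in $\Pi$. Each of $\Pi^\pm$ therefore meets two $S_3$-isotypic components nontrivially, and so is reducible on $H$. This proves Theorem 6.1.

Theorem 2 now follows from Theorems 1, 5.1 and 6.1.

## 7. Proof of Corollary 3

Let $\hat\pi$ be the completion of $\pi$. If $\hat\pi|_H$ is a finite sum of irreducible representations, then its $H$-smooth vectors form a module of finite length which contains $\pi$. So $\pi|_H$ has finite length.

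Conversely, suppose that $\pi|_H$ has finite length. For each compact open subgroup $K\le H$, the space $\pi^K$ is finite-dimensional and dense in $\hat\pi^K$, so the two are equal. Thus $\pi$ is the space of $H$-smooth vectors of $\hat\pi$, and it is admissible. The closed $H$-stable subspaces of $\hat\pi$ then correspond bijectively to the $H$-submodules of $\pi$, and the result follows. ∎

## References

[BGMT] T. C. Burness, S. Ghandour, C. Marion and D. M. Testerman, *Irreducible almost simple subgroups of classical algebraic groups*, Mem. Amer. Math. Soc. 236 (2015).

[BK] R. Brylinski and B. Kostant, *Nilpotent orbits, normality, and Hamiltonian group actions*, J. Amer. Math. Soc. 7 (1994).

[BZ] I. N. Bernstein and A. V. Zelevinsky, *Representations of the group $GL(n,F)$, where $F$ is a non-archimedean local field*, Russian Math. Surveys 31 (1976).

[Dy] E. B. Dynkin, *Maximal subgroups of the classical groups*, Trudy Moskov. Mat. Obshch. 1 (1952).

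[Fo] B. Ford, *Overgroups of irreducible linear groups, I*, J. Algebra 181 (1996).

[GG] W. T. Gan and N. Gurevich, *Nontempered A-packets of $G_2$: liftings of $\widetilde{SL}_2$*, Amer. J. Math. 128 (2006).

[GS] W. T. Gan and G. Savin, *On minimal representations definitions and properties*, Represent. Theory 9 (2005).

[Gu] R. Gustafson, *The degenerate principal series for $Sp(2n)$*, Mem. Amer. Math. Soc. 33 (1981).

[HC] Harish-Chandra, *Admissible invariant distributions on reductive $p$-adic groups*, Univ. Lecture Ser. 16, Amer. Math. Soc., 1999.

[HMS] J.-S. Huang, K. Magaard and G. Savin, *Unipotent representations of $G_2$ arising from the minimal representation of $D_4^E$*, J. reine angew. Math. 500 (1998).

[Ki] M. Kitagawa, *Lower semicontinuity of bounded property in the branching problem and sphericity of flag variety*, arXiv:2503.23749.

[Ko] T. Kobayashi, *Branching problems of Zuckerman derived functor modules*, Contemp. Math. 557 (2011).

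[KS] D. Kazhdan and G. Savin, *The smallest representation of simply laced groups*, Israel Math. Conf. Proc. 2 (1990).

[LS] H. Y. Loke and G. Savin, *On minimal representations of Chevalley groups of type $D_n$, $E_n$ and $G_2$*, Math. Ann. 340 (2008).

[Mo] C. Mœglin, *Front d'onde des représentations des groupes classiques $p$-adiques*, Amer. J. Math. 118 (1996).

[MP] A. Moy and G. Prasad, *Unrefined minimal K-types for $p$-adic groups*, Invent. Math. 116 (1994).

[MVW] C. Mœglin, M.-F. Vignéras and J.-L. Waldspurger, *Correspondances de Howe sur un corps $p$-adique*, Lecture Notes in Math. 1291, Springer, 1987.

[MW] C. Mœglin and J.-L. Waldspurger, *Modèles de Whittaker dégénérés pour des groupes $p$-adiques*, Math. Z. 196 (1987).

[Pa] D. I. Panyushev, *Projections of nilpotent orbits in a simple Lie algebra and shared orbits*, arXiv:2410.09876.

[PR] V. Platonov and A. Rapinchuk, *Algebraic groups and number theory*, Academic Press, 1994.

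[Pr] G. Prasad, *Elementary proof of a theorem of Bruhat–Tits–Rousseau and of a theorem of Tits*, Bull. Soc. Math. France 110 (1982).

[Se] G. M. Seitz, *The maximal subgroups of classical algebraic groups*, Mem. Amer. Math. Soc. 67 (1987).

[Sm] S. D. Smith, *Irreducible modules and parabolic subgroups*, J. Algebra 75 (1982).

[Te] D. M. Testerman, *Irreducible subgroups of exceptional algebraic groups*, Mem. Amer. Math. Soc. 75 (1988).

[Va] S. Varma, *On a result of Mœglin and Waldspurger in residual characteristic 2*, Math. Z. 277 (2014).
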